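\documentclass[reqno, a4paper, 11pt]{amsart}
\usepackage{amssymb, amsthm, amsmath}

\numberwithin{equation}{section}

\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ve}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\codim}{codim}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{pro}{Proposition}
\theoremstyle{definition}
\newtheorem*{notat}{Notation}

\begin{document}

\title{Dimension growth of higher order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a projective variety, of any degree and with arbitrary
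singularities, and let $1\le k\le \dim X$. We show that all but
$O(B^{\dim X+1-k+\ve})$ of its rational points of height at most $B$
lie on subvarieties of codimension less than $k$ and degree at most
$(3k)^{k+1}$. The estimate is uniform in the equations of $X$, and the
exponent is best possible. We also prove a sharp form of the
Bombieri--Pila theorem for affine varieties of every dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $X\subset\PP^{N-1}$ be a variety of dimension $m$ and degree $d$.
Here and below, varieties and subvarieties are closed, irreducible and
defined over $\overline{\Q}$. For $U\subseteq X$ and $B\ge 1$, put
$$
N_U(B):=\#\{x\in U\cap\PP^{N-1}(\Q): H(x)\le B\},
$$
where $H$ is the usual height. Trivially $N_X(B)\ll_{d,N}B^{m+1}$.
The dimension growth conjecture, in the uniform shape that goes back to
Heath-Brown \cite{HB}, asserts that
\begin{equation}\label{eq:dg}
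N_X(B)\ll_{d,N,\ve}B^{m+\ve}\qquad (d\ge 2).
\end{equation}
This was proved for $d=2$ in \cite{HB}, for $d\ge 6$ by Browning,
Heath-Brown and Salberger \cite{BHS}, and for $d\ge 4$ by Salberger
\cite{Sal}. With a constant depending on $X$, Browning \cite{Br}
obtained it for cubic hypersurfaces whose singular locus has dimension
at most $m-4$, and Salberger \cite{Sal} for all cubics. The uniform
cubic case is the subject of a recent preprint of Huang and Liu
\cite{HL}.

One can read \eqref{eq:dg} as saying that linearity is the only obstacle
to saving one power of $B$ in the trivial bound. Browning already
observed in \cite{Br} that slightly more can be saved for cubics with a
smaller singular locus. It is natural to ask what the obstacles are to
saving $k$ powers of $B$.

Answers are known in special situations. Salberger \cite{Sal} treats
surfaces, and Verzobio \cite{Ver} saves two powers on non-singular
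hypersurfaces with $m\ge 3$ and $d\ge 50$. Birch's theorem \cite{Bi}
applies to complete intersections whose singular locus has large
codimension in terms of the degrees. In the opposite direction,
repeated use of the determinant method is effective when the degrees
are very large in terms of $m$, as in the work of Salberger and Wooley
\cite{SW}. Our main result gives an answer for every variety, in terms
that involve neither $m$ nor $d$.

\begin{thm}\label{t:proj}
Let $X\subset \PP^{N-1}$ be a variety of dimension $m$ and degree $d$,
let $k$ be an integer with $1\le k\le m$, and let $\ve>0$. Let $U$ be
the complement in $X$ of the union of all subvarieties $Y\subseteq X$
with
$$
\codim_X Y<k,\qquad \deg Y\le (3k)^{k+1}.
$$
Then $U$ is Zariski open, and
$$
N_U(B)\ll_{d,N,\ve}B^{m+1-k+\ve}.
$$
\end{thm}

For $k=1$ this only recovers \eqref{eq:dg} for $d\ge 10$, so the new
content lies in $k\ge 2$. To see how sharp the theorem is, recall a
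consequence of the Lefschetz hyperplane theorem: on a non-singular
complete intersection $X$, every subvariety of codimension less than
$m/2$ has degree divisible by $d$. For large $d$, the hypersurface
$$
x_1^d+\cdots+x_{k+1}^d=x_{k+2}^d+\cdots+x_{2k+2}^d
$$
therefore has $U=X$. It contains a rational linear space of codimension
$k$, so the exponent $m+1-k$ is optimal. Next, take a non-singular
complete intersection of $k-1$ quadrics over $\Q$, of large dimension
and with a rational point. It has $N_X(B)\gg B^{m+2-k}$ by \cite{Bi}.
Hence $(3k)^{k+1}$ cannot be replaced by any number less than
$2^{k-1}$.

For integral points we can determine exactly how the degrees of
subvarieties govern the exponent.

\begin{thm}\label{t:aff}
Let $X\subset\A^N$ be a variety of dimension $n\ge 1$ and degree $d$.
Let $\lambda>1$, $0\le s\le n$ and $\ve>0$ be real numbers. Let $U$ be
the set of $\x\in X$ such that
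\begin{equation}\label{eq:hyp}
\deg Y\ge \lambda^{\dim Y-s}
\end{equation}
for every subvariety $Y\subseteq X$ containing $\x$. Then
$$
\#\{\x\in U\cap\Z^N: |\x|\le B\}\ll_{d,N,\ve}B^{s+(n-s)/\lambda+\ve}.
$$
\end{thm}

The choice $s=n-1$, $\lambda=d$ gives Pila's bound
$O(B^{n-1+1/d+\ve})$ from \cite{Pi}, which for curves is the theorem of
Bombieri and Pila \cite{BP}. The choice $n=2$, $s=0$,
$\lambda=\sqrt d$ gives the exponent $2/\sqrt d$ that Salberger
\cite{Sal} found for affine surfaces.

The exponent in Theorem \ref{t:aff} is attained for all integers $s$
and $\lambda$. Take $X=\A^s\times\Gamma^{n-s}$, where $\Gamma$ is the
curve $\{(t,t^\lambda)\}$, with coordinates $u_i,t_i,t_i^\lambda$. It
has $\gg B^{s+(n-s)/\lambda}$ integral points in the box. The function
field of any subvariety $Y$ has a transcendence basis consisting of
some $u_i$ and at least $\dim Y-s$ of the $t_i$. On replacing these
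$t_i$ by $t_i^\lambda$ we get a generically finite linear projection of
$Y$, of degree at least $\lambda^{\dim Y-s}$. Thus $U=X$.

Theorem \ref{t:aff} also has consequences for rational points. For a
point $x$ of a projective variety $X$, define
$$
\gamma(x):=\min_{x\in Y\subseteq X}\big(\codim_XY+\log_2\deg Y\big).
$$

\begin{cor}\label{c:inv}
Let $X\subset\PP^{N-1}$ have dimension $m$ and degree $d$, and let
$\kappa\ge 0$. Then $U=\{x\in X:\gamma(x)\ge\kappa\}$ satisfies
$N_U(B)\ll_{d,N,\ve}B^{m+1-\kappa/2+\ve}$.
\end{cor}

Intersections of quadrics show that $\kappa/2$ cannot be raised beyond
$\kappa$.

Now let $a(X)$ be the least $t\ge 0$ such that, on a resolution of $X$,
the canonical class plus $t$ times the hyperplane class is
pseudo-effective. The conjecture of Batyrev and Manin \cite{BM}
predicts the exponent $a(X)+\ve$ on a small enough dense open set. This
is a saving of $g(X):=m+1-a(X)$ over the trivial exponent.

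\begin{cor}\label{c:bm}
Every variety $X\subset\PP^{N-1}$ of dimension $m\ge 2$ and degree $d$
has a dense open subset $U$ with
$$
N_U(B)\ll_{d,N,\ve}B^{m+1-\frac12\log_2(1+g(X))+\ve}.
$$
\end{cor}

The logarithm leaves this well short of the conjecture. It does show,
with no hypothesis on the variety, that the true saving tends to
infinity with the predicted one.

The proofs use Heath-Brown's $p$-adic determinant method \cite{HB}. In
that method one normally fixes all the coordinates of a point to the
same modulus. We instead fix the $i$th coordinate modulo $q^{r_i}$, and
let the set being counted dictate the exponents $r_i$. The determinant
then bounds a product of the $r_i$, while the number of points is
controlled by their sum. For this to work, certain auxiliary varieties
must be non-singular modulo $q$ at the points concerned, although they
themselves depend on $q$. We break this circle by comparing moduli that
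differ in one prime factor. That idea comes from Salberger's global
determinant method \cite{Sal}, and we combine it with Ramsey's theorem.

\begin{notat}
We write $|\x|$ for the maximum norm. If $J\subseteq\{1,\dots,N\}$ then
$\x_J=(x_i)_{i\in J}$. The degree of an affine variety is that of its
projective closure. For an affine linear space $Y\subseteq\A^N$, we let
$\Lambda(Y)$ be the lattice of integer vectors parallel to $Y$. Unless
stated otherwise, implied constants may depend on $d$, $N$ and $\ve$,
and on nothing else.
\end{notat}

\section{Preliminaries}\label{s:prelim}

We use B\'ezout's theorem in the following form. If a polynomial of
degree $e$ does not vanish on a variety $Z$, then its zero set in $Z$
is a union of varieties of dimension $\dim Z-1$, whose degrees sum to
at most $e\deg Z$. The next lemma collects the other standard facts
that we need.

\begin{lem}\label{l:geo}
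Let $Z\subseteq\A^N$ be a variety of dimension $j$ and degree $\delta$.
\begin{enumerate}
\item[(i)] The polynomials of degree at most $\delta$ that vanish on
$Z$ have common zero set $Z$. Their gradients span the conormal space
at every non-singular point.
\item[(ii)] Some polynomial of degree at most $N\delta$ vanishes on the
singular locus of $Z$, but not on $Z$.
\item[(iii)] For every integer $D\ge 1$ there are
$\delta\binom{D+j}{j}$ monomials that are linearly independent on $Z$,
have degree at most $D+\delta-1$, and have average degree at most
$jD/(j+1)+\delta-1$.
\item[(iv)] If $Z\ne\{\mathbf 0\}$, then the closure of the image of
$Z\setminus\{\mathbf 0\}$ in $\PP^{N-1}$ has dimension at least $j-1$
and degree at most $\delta$.
\end{enumerate}
Furthermore, let $X\subset\PP^{N-1}$ be a variety of degree $d$.
\begin{enumerate}
\item[(v)] The union of the subvarieties of $X$ of dimension $j$ and
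degree at most $\delta$ is the zero set of a collection of forms of
degree $O_{d,N,\delta}(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), one takes the cones over $Z$ with a general vertex of
dimension $N-j-2$, as in \cite[\S1]{Mu}. A suitable Jacobian minor of
these polynomials gives (ii).

For (iii), let $\ell_0,\dots,\ell_j$ be general linear forms. The
function field of $Z$ has degree $\delta$ over
$\overline{\Q}(\ell_1,\dots,\ell_j)$ and is generated by $\ell_0$. So
the products $\ell_0^{b_0}\cdots\ell_j^{b_j}$ with $b_0<\delta$ and
$b_1+\cdots+b_j\le D$ are linearly independent on $Z$. The average of
$b_1+\cdots+b_j$ is $jD/(j+1)$. By multilinearity of the exterior
product, we may select one monomial from each product without losing
independence.

Part (iv) holds because projection from a point does not increase the
degree. For (v), consider the triples $(X,Y,x)$ in which $X,Y$ are
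effective cycles of given dimensions and degrees, with supports
satisfying $x\in Y\subseteq X$. These form a closed subset of the
product of two Chow varieties and $\PP^{N-1}$. Chow varieties are
projective, so forgetting $Y$ leaves a closed set. The union in (v) is
a fibre of a fixed finite union of such sets.
\end{proof}

Both theorems rest on the following statement about an arbitrary set of
integral points. Its proof occupies \S\S\ref{s:det}--\ref{s:end}.

\begin{pro}\label{p:main}
Let $X\subseteq\A^N$ be a variety of dimension $n\ge 1$ and degree $d$,
and let $\ve>0$. Let $S$ be a non-empty set of points
$\x\in X\cap\Z^N$ with $|\x|\le B$. Then there exist $\x\in S$ and real
numbers
$$
1\ge w_1\ge\cdots\ge w_n\ge w_{n+1}=0
$$
such that
\begin{equation}\label{eq:sum}
\#S\ll B^{w_1+\cdots+w_n+\ve}
\end{equation}
and the following holds. Whenever $w_j>w_{j+1}$, there is a subvariety
$Y_j\subseteq X$ of dimension $j$ through $\x$, with
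\begin{equation}\label{eq:prod}
w_1\cdots w_j\deg Y_j\le 1.
\end{equation}
If $Y_j$ is linear, then $\Lambda(Y_j)$ has rank $j$ and determinant at
most $c_NB^{j-w_1-\cdots-w_j}$, where $c_N$ depends only on $N$.
\end{pro}

In the rest of this section we deduce the results of the introduction.

\subsection{Deduction of Theorem \ref{t:aff} and the corollaries}

Apply Proposition \ref{p:main} to the set counted in Theorem
\ref{t:aff}, and let $j$ be the number of indices with
$w_i\ge 1/\lambda$. We claim that
$$
\sum_{i\le j}\log_\lambda(\lambda w_i)\le s.
$$
This is trivial if $j=0$. Otherwise $w_j>w_{j+1}$, and the claim
follows from \eqref{eq:prod} and \eqref{eq:hyp}. The function
$u\mapsto\lambda^{u-1}$ is convex on $[0,1]$, so that
$$
w\le \lambda^{-1}+(1-\lambda^{-1})\log_\lambda(\lambda w)
\qquad(\lambda^{-1}\le w\le 1).
$$
Hence $w_1+\cdots+w_n\le n/\lambda+(1-1/\lambda)s$, and Theorem
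\ref{t:aff} follows from \eqref{eq:sum}.

In Corollary \ref{c:inv} we may assume that $\kappa\le m$, since $U$ is
otherwise empty. Consider the affine cone over $X$, which has dimension
$n=m+1$. By Lemma \ref{l:geo}(iv), a subvariety $Y$ of the cone that
contains a non-zero vector above $U$ satisfies
$n-\dim Y+\log_2\deg Y\ge\kappa$. So Theorem \ref{t:aff} applies with
$\lambda=2$ and $s=n-\kappa$, and gives the result.

For Corollary \ref{c:bm}, take $\kappa=\log_2(m+2-a(X))$, which is at
most $m$. The set $U$ in Corollary \ref{c:inv} is open by Lemma
\ref{l:geo}(v), and we must show that it is non-empty. If it were
empty, $X$ would be dominated by a family of subvarieties $Y$ of some
codimension $c$ and degree $\delta$, with $2^c\delta<2^\kappa$. In
particular $j:=m-c\ge 1$. A general member of a dominant family
satisfies $a(Y)\le a(X)$, by \cite[Proposition 4.1]{LTT}.

Let $K$ and $L$ be the canonical and hyperplane classes on a resolution
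of $Y$. A general curve section has genus at most
$(\delta-1)(\delta-2)/2$, so adjunction gives
$K\cdot L^{j-1}\le\delta(\delta-j-2)$. Since
$(K+a(Y)L)\cdot L^{j-1}\ge 0$, we get $a(Y)\ge j+2-\delta$. Thus
$$
2^\kappa=m+2-a(X)\le c+\delta\le 2^c\delta,
$$
which is a contradiction.

\subsection{Deduction of Theorem \ref{t:proj}}

Here more is needed, since a family of linear spaces of codimension $k$
could contribute slightly more than $B^{m+1-k}$ points without
violating \eqref{eq:prod}. We first show that this is the only
difficulty, and then remove it by a descent on $B$. The set $U$ is open
by Lemma \ref{l:geo}(v). Put
$$
h:=m+1-k,\qquad \rho:=\frac{k}{3k+1}<\frac13 .
$$
Let $\cN(B)$ be the number of non-zero $\x\in\Z^N$ with $|\x|\le B$ and
$[\x]\in U$. Let $\cL$ be the set of primitive lattices
$\Lambda\subset\Z^N$ of rank $h$ whose projective span lies in $X$ and
meets $U$.

\begin{lem}\label{l:lin}
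We have $\cN(B)\ll B^{h+\rho+\ve}$. Moreover, all but $O(B^{h+\ve})$ of
the vectors counted by $\cN(B)$ lie in some $\Lambda\in\cL$ with
$\det\Lambda\le c_NB^\rho$.
\end{lem}

\begin{proof}
Apply Proposition \ref{p:main} to the affine cone over $X$, of
dimension $n=h+k$, and to any non-empty set $S$ of vectors counted by
$\cN(B)$. Suppose that $\sum w_i>h$. We will show that
$\sum w_i<h+\rho$, and that $\x$ lies in a lattice of the stated kind.
The two assertions then follow on taking for $S$ first all the vectors,
and then those lying in no such lattice.

Write $w=w_{h+1}$ and $\eta=\sum_{i\le h}(1-w_i)$. Our supposition
gives
$$
0\le\eta<\sum_{i>h}w_i\le kw.
$$
Let $j\ge h+1$ be the largest index with $w_j=w$. Since $[\x]\in U$,
Lemma \ref{l:geo}(iv) shows that $\deg Y_j>(3k)^{k+1}$. In particular
$w<1$, by \eqref{eq:prod}. Concavity of the logarithm gives
$w_i\ge w^{(1-w_i)/(1-w)}$ for $i\le h$. Hence
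$$
(3k)^{-k-1}>w_1\cdots w_j\ge w^{k+\eta/(1-w)}\ge w^{k/(1-w)}.
$$
The last expression increases with $w$ on $(0,1)$. At $w=1/(3k+1)$ it
equals $(3k+1)^{-k-1/3}$. This exceeds $(3k)^{-k-1}$, because
$(1+\frac1{3k})^{k+1/3}\le e^{4/9}<3^{2/3}$. Therefore $w<1/(3k+1)$,
whence $\eta<\rho$ and $\sum w_i<h+\rho$.

Now $w_h\ge 1-\eta>w$, so that $Y_h$ is defined. We have
$w_1\cdots w_h\ge 1-\eta>1/2$, so $Y_h$ is linear by \eqref{eq:prod}.
It contains the origin, since its image would otherwise span a linear
space of codimension $k-1$ in $X$ through $[\x]$. Thus
$\x\in\Lambda(Y_h)\in\cL$, and $\det\Lambda(Y_h)\le c_NB^\eta$.
\end{proof}

Recall from \cite[Lemma 1]{HB} that a lattice $\Lambda\subset\Z^N$ of
rank $h$ has a basis $\bb_1,\dots,\bb_h$ with
$\prod|\bb_i|\asymp\det\Lambda$, for which
$|\sum c_i\bb_i|\asymp\max|c_i||\bb_i|$. Each $|\bb_i|$ lies between
$1$ and $O(\det\Lambda)$. So if $\det\Lambda\ll B$, then $\Lambda$
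contains $O(B^h/\det\Lambda)$ vectors with $|\x|\le B$.

\begin{lem}\label{l:desc}
Suppose that $\cN(B)\ll B^{h+\theta}$ for all $B\ge 1$, where
$0<\theta<1/3$. Then for $Q\ge 1$ we have
$$
\#\{\Lambda\in\cL:\det\Lambda\le Q\}\ll_\theta Q^{1+3\theta}.
$$
\end{lem}

\begin{proof}
We may assume that $Q$ is large. Take $B=Q^3$, and let $\Lambda$ be one
of the lattices in question. The vectors $\sum c_i\bb_i$ with
$|c_i|\le B/(h|\bb_i|)$ have norm at most $B$. They number $\gg B^h/Q$,
and each $c_i$ takes $\gg Q^2$ values. By Lemma \ref{l:geo}(v), some
non-constant form of degree $O(1)$ vanishes on $X\setminus U$ but not
on $\Lambda$. It is non-zero on at least half of our vectors. So
$\Lambda$ contributes $\gg B^h/Q$ vectors to $\cN(B)$.

Two distinct primitive lattices of rank $h$ share only $O(B^{h-1})$
vectors of norm at most $B$. Hence there is a constant $c>0$ such that
any $M\le cQ^2$ of the lattices together contribute $\gg MB^h/Q$
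vectors. By hypothesis this forces $M\ll QB^\theta=Q^{1+3\theta}$. As
$1+3\theta<2$ and $Q$ is large, the value $M=\lfloor cQ^2\rfloor$ is
impossible. We may therefore take $M$ to be the total number of
lattices.
\end{proof}

By Lemma \ref{l:lin}, the hypothesis of Lemma \ref{l:desc} holds for
any $\theta\in(\rho,1/3)$. Whenever it holds, the two lemmas and a
dyadic summation give
$$
\cN(B)\ll B^{h+\ve}+
\sum_{\substack{\Lambda\in\cL\\ \det\Lambda\le c_NB^\rho}}
\frac{B^h}{\det\Lambda}
\ll_\theta B^{h+\ve}+B^{h+3\rho\theta}.
$$
Thus $\theta$ may be replaced by $\max\{\ve,3\rho\theta\}$. Since
$3\rho<1$, after $O(1)$ steps we reach $\cN(B)\ll B^{h+\ve}$. This
proves Theorem \ref{t:proj}, subject to Proposition \ref{p:main}.

\section{Congruence classes: the determinant}\label{s:det}

From now on we assume, as we may, that $1/\ve$ is an integer. We set
$$
R:=6N/\ve .
$$
Let $\x\in\Z^N$ be a non-singular point of a variety $Z\subseteq\A^N$.
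Call $J\subseteq\{1,\dots,N\}$ a \emph{chart} for $(Z,\x)$ if the map
$\uu\mapsto\uu_J$ is a bijection from the tangent space of $Z$ at $\x$
to $\A^J$. Call a prime $p$ \emph{good} for $(Z,\x)$ if, for every
chart $J$, there is a vector $\phi$ of $N$ power series over $\Z_p$
such that
\begin{equation}\label{eq:phi}
\y=\phi(\y_J-\x_J)
\end{equation}
for all $\y\in Z\cap\Z^N$ with $\y\equiv\x\bmod p$. The next result is
a version of the usual determinant estimate in which each coordinate
has its own modulus.

\begin{pro}\label{p:det}
Let $Z$ have dimension $j\ge 1$ and degree $\delta$, let $J$ be a chart
for $(Z,\x)$, and let $q>1$ be a product of distinct good primes. For
$i\in J$, let $r_i\ge 1$ be an integer, write $q^{r_i}=B^{v_i}$, and
assume that $v_i\le 3$. Let $T$ be a set of points $\y\in Z\cap\Z^N$,
including $\x$, with
$$
|\y|\le B,\qquad \y\equiv\x\bmod q,\qquad
y_i\equiv x_i\bmod q^{r_i}\quad(i\in J).
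$$
Assume that every polynomial of degree at most $R\delta$ that vanishes
on $T$ also vanishes on $Z$. If $B$ is large in terms of
$N,\delta,\ve$, then
$$
\delta\prod_{i\in J}v_i\le(1+\ve)^j.
$$
If $\delta=1$, then $\Lambda(Z)$ has rank $j$ and determinant
$O_N(B^{j-\sum v_i})$.
\end{pro}

\begin{proof}
Put $D=5N\delta/\ve$ and $\mu=\delta\binom{D+j}{j}$. Let
$f_1,\dots,f_\mu$ be the monomials from Lemma \ref{l:geo}(iii). Their
degrees are at most $R\delta$, so they are linearly independent on $T$.
We can therefore find $\y_1,\dots,\y_\mu\in T$ for which the integer
$\mathcal D=\det(f_a(\y_b))$ is non-zero. If $B\ge\mu$ then
$\mu!\le B^\mu$, and so
\begin{equation}\label{eq:up}
\log_B|\mathcal D|\le\mu\Big(\frac{jD}{j+1}+\delta\Big).
\end{equation}

Let $p\mid q$. By \eqref{eq:phi}, each $f_a(\y)$ is a power series over
$\Z_p$ in the quantities $t_i=y_i-x_i$, for $i\in J$. On $T$, the
monomial $\mathbf t^\alpha$ is divisible by $p^{\rr\cdot\alpha}$.
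Expand $\mathcal D$ by the Cauchy--Binet formula, and do this for each
$p\mid q$. We find that $q^E\mid\mathcal D$, where $E$ is the least sum
of $\rr\cdot\alpha$ over $\mu$ distinct exponent vectors $\alpha$.

Attach the unit cube $\alpha+[0,1]^j$ to each of these vectors. This
gives a region of volume $\mu$ in the positive orthant, over which the
integral of $\rr\cdot\uu$ is $E+\frac{\mu}{2}\sum r_i$. Among all
regions of that volume in the orthant, the integral is least for the
simplex $\rr\cdot\uu\le\tau$, where
$$
\tau^j=j!\,\mu\prod r_i\ge D^j\delta\prod r_i .
$$
Its value there is $\mu j\tau/(j+1)$. It follows that
$$
\log_B|\mathcal D|\ge
\mu\Big(\frac{jD}{j+1}\Big(\delta\prod v_i\Big)^{1/j}-\frac{3N}{2}\Big).
$$
Comparison with \eqref{eq:up} yields
$$
\Big(\delta\prod v_i\Big)^{1/j}\le 1+\frac{2\delta+3N}{D}\le 1+\ve,
$$
which is the first assertion.

Now suppose that $\delta=1$, and write $\Lambda=\Lambda(Z)$. The set
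$T$ spans $Z$ affinely. Hence the lattice
$$
\Lambda'=\{\uu\in\Lambda: q^{r_i}\mid u_i\text{ for }i\in J\}
$$
contains $j$ independent vectors of norm at most $2B$. Both lattices
therefore have rank $j$, and $\det\Lambda'\ll_NB^j$.

Let $p\mid q$, and let $\uu\in\Lambda$ satisfy
$\uu_J\equiv\mathbf 0\bmod p$. Taking $\y=\x+p\uu$ in \eqref{eq:phi}
gives
$$
p\uu=\phi(p\uu_J)-\phi(\mathbf 0)\equiv\mathbf 0\bmod p^2,
$$
so that $\uu\in p\Lambda$. The image of $\Lambda$ in $\Z^J$ thus has
index coprime to $q$. Therefore
$[\Lambda:\Lambda']=\prod q^{r_i}=B^{\sum v_i}$, and the second
assertion follows.
\end{proof}

\section{Congruence classes: the choice of modulus}\label{s:mod}

Let $X$ and $S$ be as in Proposition \ref{p:main}. We need a substitute
for the Zariski closure of a finite set. Define
$$
\Delta_n:=d,\qquad \Delta_{j-1}:=R\Delta_j^2\quad(1\le j\le n).
$$
The \emph{rank} of a non-empty set $T\subseteq S$ is the least $j$ such
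that $T$ lies in a subvariety $Z\subseteq X$ of dimension $j$ and
degree at most $\Delta_j$. We call such a $Z$ a \emph{hull} of $T$ if,
in addition, every polynomial of degree at most $R\Delta_j$ that
vanishes on $T$ also vanishes on $Z$. A set need not have a hull. The
aim of this section is the following result.

\begin{pro}\label{p:mod}
Let $B$ be large in terms of $d,N,\ve$. There exist a square-free
integer $q$ with $2B<q^R\le B^3$, and sets $G\subseteq S'\subseteq S$
with $\#G\gg\#S$, that have the following property. For every $\x\in G$
and every $\rr\in\{1,\dots,R\}^N$, the set
$$
T(\x,\rr):=\{\y\in S': y_i\equiv x_i\bmod q^{r_i}\text{ for }1\le i\le N\}
$$
has a hull $Z(\x,\rr)$, the point $\x$ is non-singular on it, and every
prime $p\mid q$ is good for $(Z(\x,\rr),\x)$.
\end{pro}

We begin with three properties of hulls.

\begin{lem}\label{l:mono}
If $T'\subseteq T$ have hulls $Z'$ and $Z$, then $Z'\subseteq Z$. In
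particular, a set has at most one hull.
\end{lem}

\begin{proof}
The ranks satisfy $j'\le j$, so that $\Delta_j\le\Delta_{j'}$. By Lemma
\ref{l:geo}(i), $Z$ is cut out by polynomials of degree at most
$\Delta_j$. These vanish on $T'$, and hence on $Z'$.
\end{proof}

\begin{lem}\label{l:bad}
There is an integer $A=A(d,N,\ve)$ with the following property. Let
$B\ge 2$, let $Z$ be the hull of a set $T\subseteq S$, and let
$\x\in T$ be non-singular on $Z$. Then the primes that are not good for
$(Z,\x)$ have product at most $B^A$.
\end{lem}

\begin{proof}
Let $j=\dim Z$. A polynomial of degree at most $\Delta_j$ vanishes on
$Z$ exactly when it vanishes on $T$. By Cramer's rule, the space of
such polynomials has a basis with integer coefficients of size
$B^{O(1)}$. Let $J$ be a chart. By Lemma \ref{l:geo}(i), we can pick
$N-j$ members of this basis whose Jacobian determinant at $\x$, with
respect to the variables outside $J$, is non-zero. This determinant is
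an integer of size $B^{O(1)}$.

Suppose that $p$ does not divide it. The formal implicit function
theorem over $\Z_p$ then solves the $N-j$ equations by a power series
$\phi$ with $\phi(\mathbf 0)=\x$. The uniqueness in Hensel's lemma
gives \eqref{eq:phi}. As there are at most $2^N$ charts, the lemma
follows.
\end{proof}

\begin{lem}\label{l:reg}
Let $K$ equivalence relations on $S$ be given. There exist
$G\subseteq S'\subseteq S$ with $\#G\gg_K\#S$ such that, for every
$\x\in G$ and each of the relations, the class of $\x$ in $S'$ has a
hull on which $\x$ is non-singular.
\end{lem}

\begin{proof}
Put $\sigma=1/(4K\Delta_0)$. Call a non-empty set $T$ \emph{unstable}
if it has a subset of smaller rank with at least $\sigma\#T$ elements,
and \emph{stable} otherwise.

Suppose that $T$ is stable of rank $j$, and let $Z$ be as in the
definition of rank. Let $f$ be a polynomial of degree at most
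$R\Delta_j$ that does not vanish on $Z$. If $j=0$ then $f$ has no zero
on $Z$. Otherwise its zeros on $Z$ form at most $\Delta_0$ varieties of
dimension $j-1$ and degree at most $\Delta_{j-1}$. Each of these
contains fewer than $\sigma\#T$ points of $T$. So $f$ vanishes at no
more than $\#T/(4K)$ points of $T$. It follows that $Z$ is the hull of
$T$. By Lemma \ref{l:geo}(ii), it also follows that at most $\#T/(4K)$
points of $T$ are singular on $Z$.

Now start with $S'=S$. Suppose that, for one of the relations, the
unstable classes in $S'$ contain at least $\#S'/(4K)$ points in all. In
each such class choose a subset as in the definition of instability,
and replace $S'$ by the union of these subsets. This retains a
proportion at least $\sigma/(4K)$ of the points. The largest rank of a
class goes down for the relation in question, and does not go up for
any other. The process therefore stops after at most $nK$ steps.

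Finally, remove from $S'$ each point that, for some relation, lies in
an unstable class or is singular on the hull of its class. At least
half of $S'$ remains, and we take this to be $G$.
\end{proof}

It is essential that the numbers $\Delta_j$ and $A$ do not depend on
$K$, since this lets us use as many primes as we please.

\begin{proof}[Proof of Proposition \ref{p:mod}]
Put
$$
M:=nR^N,\qquad P:=(2B)^{1/(MR)},\qquad L':=2M+1+AMR^{N+1}.
$$
By Ramsey's theorem there is an integer $L=O(1)$ with the following
property. If the subsets of an $L$-element set are coloured with
$(n+1)^{R^N}$ colours, then there is an $L'$-element subset within
which the colour of a set of size at most $2M+1$ depends only on its
size. Since $B$ is large, we may fix a set $\cP$ of $L$ primes in
$(P,2P]$. For $I\subseteq\cP$, let $q_I$ be the product of the primes
in $I$.

Apply Lemma \ref{l:reg} to the $2^LR^N$ relations
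$$
y_i\equiv x_i\bmod q_I^{r_i}\qquad(1\le i\le N),
$$
indexed by $I\subseteq\cP$ and $\rr\in\{1,\dots,R\}^N$. This gives sets
$G_0\subseteq S'$. Fix $\x\in G_0$, and let $Z(I,\rr)$ be the hull of
the corresponding class of $\x$. Colour $I$ by the function
$\rr\mapsto\dim Z(I,\rr)$, and let $\cP'\subseteq\cP$ be the set of
$L'$ primes that Ramsey's theorem provides.

For $I\subseteq\cP'$ of size $l\le 2M+1$, the sum
$\sum_\rr\dim Z(I,\rr)$ depends only on $l$. It lies in $[0,M]$, and it
does not increase with $l$, by Lemma \ref{l:mono}. So it takes the same
value at $l$ and at $l+1$ for some $l\in[M,2M]$.

Suppose that $I,I'\subset\cP'$ have this size $l$ and differ in one
element. Then $Z(I\cup I',\rr)$ lies in both $Z(I,\rr)$ and
$Z(I',\rr)$, and all three have the same dimension. Being irreducible,
they coincide. Any two $l$-element subsets of $\cP'$ are linked by a
chain of such exchanges. Hence, for each $\rr$, the variety $Z(I,\rr)$
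is the same for every $l$-element set $I\subset\cP'$.

We are left with at most $R^N$ varieties. By Lemma \ref{l:bad}, for
each of them at most $AMR$ primes exceeding $P$ fail to be good at
$\x$. Our choice of $L'$ therefore allows us to find an $l$-element set
$I\subset\cP'$ whose primes are good for all of them.

The set $I$ depends on $\x$, but a single set $I$ serves for a subset
$G\subseteq G_0$ with $\#G\ge 2^{-L}\#G_0$. Take $q=q_I$. Then
$$
2B=P^{MR}<q^R\le(2P)^{2MR}\le B^3
$$
for large $B$, as required.
\end{proof}

\section{Proof of Proposition \ref{p:main}}\label{s:end}

If $B$ is bounded in terms of $d,N,\ve$, we take every $w_i$ to be
zero. Otherwise let $q$, $G$ and $S'$ be as in Proposition \ref{p:mod}.
Starting from a class that contains a single point, we relax the
congruences one power of $q$ at a time. A coordinate is relaxed no
further once it has entered a chart for the hull.

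\subsection{Choosing the exponents}

Fix $\x\in G$. For $t=R,R-1,\dots,1$ we define a vector $\rr^{(t)}$,
put
$$
T_t:=T(\x,\rr^{(t)}),\qquad Z_t:=Z(\x,\rr^{(t)}),
$$
and choose a chart $J_t$ for $(Z_t,\x)$. Begin with
$\rr^{(R)}=(R,\dots,R)$. Since $q^R>2B$, we have $T_R=Z_R=\{\x\}$ and
$J_R=\emptyset$. Given $\rr^{(t+1)}$ and $J_{t+1}$, set
$$
r_i^{(t)}:=
\begin{cases}
r_i^{(t+1)}, &\text{if } i\in J_{t+1},\\
t, &\text{otherwise.}
\end{cases}
$$
Then $T_{t+1}\subseteq T_t$, so $Z_{t+1}\subseteq Z_t$ by Lemma
\ref{l:mono}. The coordinates indexed by $J_{t+1}$ are linearly
independent on the tangent space of $Z_{t+1}$ at $\x$, and hence on
that of $Z_t$. We may therefore extend $J_{t+1}$ to a chart $J_t$.

There are $O(1)$ possible sequences $(J_t)$. So one sequence is shared
by all the points of a set $G'\subseteq G$ with $\#G'\gg\#S$. These
points share the vectors $\rr^{(t)}$ as well. For $i\in J_1$, let $r_i$
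be the largest $t$ with $i\in J_t$, and write $q^{r_i}=B^{v_i}$. Then
$0<v_i\le 3$, and
\begin{equation}\label{eq:r}
J_t=\{i\in J_1: r_i\ge t\},\qquad
r_i^{(t)}=
\begin{cases}
r_i, &\text{if } i\in J_t,\\
t, &\text{otherwise.}
\end{cases}
\end{equation}

\subsection{Counting the classes}

Let $\nu_t$ be the number of distinct sets $T(\x,\rr^{(t)})$ with
$\x\in G'$, so that $\nu_R=\#G'$. We claim that
\begin{equation}\label{eq:nu}
\nu_{t+1}\le q^{\#J_t-\#J_{t+1}}\nu_t\qquad(1\le t<R).
\end{equation}
Take $\x\in G'$ and $\y\in T_t$. Then $\y\in Z_t$ and
$\y\equiv\x\bmod q$. Every $p\mid q$ is good for $(Z_t,\x)$, so
\eqref{eq:phi} shows that $\y\bmod q^{t+1}$ is determined by
$\y_{J_t}\bmod q^{t+1}$. The coordinates indexed by $J_{t+1}$ are
constant modulo $q^{t+1}$ on $T_t$. The remaining coordinates are
constant modulo $q^t$. So $T_t$ meets at most $q^{\#J_t-\#J_{t+1}}$
residue classes modulo $q^{t+1}$. By \eqref{eq:r}, two points of $T_t$
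that are congruent modulo $q^{t+1}$ lie in the same class for
$\rr^{(t+1)}$. This proves \eqref{eq:nu}.

Trivially $\nu_1\le q^{N-\#J_1}\prod_{i\in J_1}q^{r_i}$. We multiply
the inequalities \eqref{eq:nu} and note that
$q^N\le B^{3N/R}\le B^\ve$. This gives
\begin{equation}\label{eq:count}
\#S\ll\nu_R\le q^{\#J_1}\nu_1\le B^{\ve+\sum_{i\in J_1}v_i}.
\end{equation}

\subsection{Conclusion}

Fix any $\x\in G'$. Arrange the numbers $v_i/(1+\ve)$, for $i\in J_1$,
in decreasing order, and append zeros to obtain $w_1,\dots,w_{n+1}$.

Suppose that $w_j>w_{j+1}$. By \eqref{eq:r} there is a $t$ with
$\#J_t=j$, for which $w_1,\dots,w_j$ are the numbers $v_i/(1+\ve)$ with
$i\in J_t$. Take $Y_j=Z_t$. This is the hull of $T_t$, and its degree
is at most $\Delta_j=O(1)$. Proposition \ref{p:det} therefore applies,
with $J=J_t$ and $T=T_t$. It gives \eqref{eq:prod}, together with the
assertion about $\Lambda(Y_j)$ when $Y_j$ is linear.

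If $w_1>0$, then \eqref{eq:prod} for the least such $j$ reads
$w_1^j\deg Y_j\le 1$, so that $w_1\le 1$. Finally, \eqref{eq:count}
gives
$$
\#S\ll B^{w_1+\cdots+w_n+(n+1)\ve}.
$$
Since $\ve$ was arbitrarily small, Proposition \ref{p:main} follows.

\end{document}
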